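\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\H{\mathbb{H}}
\def\eps{\varepsilon}
\def\sym{\operatorname{sym}}
\def\bd{\mathbf{d}}
\def\bt{\mathbf{t}}
\def\bn{\mathbf{n}}

\title{The Hyperbolic Plane in $\E^3$: Bounded beyond $C^{1,1/3}$,\\ Proper in $C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct an isometric embedding of $\H^2$ into $\E^3$ of class $C^{1,\alpha_0}$, with $\alpha_0>1/3$, whose limit set is a round circle. It extends to the closed Poincar\'e disk with any prescribed non-Lipschitz modulus of continuity. The construction rests on a Nash--Kuiper theorem for plane domains that passes the exponent $1/3$, by means of corrugations with curved wavefronts. We show that no bounded isometric immersion of $\H^2$ is $C^{1,\alpha}$ with $\alpha>2/3$. Without boundedness we reach the optimal class: $\H^2$ has a proper $C^{1,1}$ isometric embedding into $\E^3$, whose limit set at infinity is a closed curve of Hausdorff dimension~1.
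\end{abstract}

\tableofcontents

\section{Introduction}

An isometric copy of the hyperbolic plane $\H^2$ in $\E^3$ cannot be of class $C^2$, by the theorems of Hilbert and Efimov~\cite{hilbert,efimov}. It can be of class $C^1$, by the work of Nash and Kuiper~\cite{nash54,kuiper}. Borrelli, Denis, Lazarus, Theilli\`ere and Thibert~\cite{BDLTT} studied how such a copy may behave at infinity. Let $D^2$ be the closed unit disk, and identify $\H^2$ with its interior, endowed with $h=4(1-|x|^2)^{-2}|dx|^2$. Their main theorem gives a $C^1$ isometric embedding of $\H^2$ that extends to $D^2$ as a $\beta$-H\"older map for all $\beta<1$. Its \emph{limit set}, the image of $\partial D^2$, is a closed curve of Hausdorff dimension~1.

We sharpen each of these conclusions. Regularity classes on open surfaces are understood locally, and $D^2$ is viewed inside a plane of $\E^3$.

\begin{thm}\label{thm:bounded}
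There is an absolute constant $\alpha_0>1/3$ with the following property. Let $\omega:\,]0,2]\to\,]0,\infty[$ be nondecreasing, with $\omega(t)/t\to\infty$ as $t\to0$. There exists an injective continuous map $f:D^2\to\E^3$ such that
\begin{itemize}
\item its restriction to the interior is a $C^{1,\alpha_0}$ isometric embedding of $\H^2$,
\item it is the identity on $\partial D^2$, so that its limit set is the unit circle,
\item $|f(x)-f(y)|\le C\,\omega(|x-y|)$ for some $C$ and all $x\ne y$.
\end{itemize}
\end{thm}

\noindent
The choice $\omega(t)=t\log(10/t)$ recovers the theorem of~\cite{BDLTT}. The condition on $\omega$ is sharp in the sense that $f$ cannot be Lipschitz, since $|df|$ is unbounded.

\paragraph{The exponent $1/3$.}
The Nash--Kuiper theorem for disks in $\E^3$ was proved in $C^{1,\alpha}$ for $\alpha<1/7$ by Conti, De Lellis and Sz\'ekelyhidi~\cite{CDS}, following Borisov, and for $\alpha<1/5$ by De Lellis, Inauen and Sz\'ekelyhidi~\cite{DIS}. Cao and Sz\'ekelyhidi~\cite{CS} extended the latter range to compact surfaces. Cao, Hirsch and Inauen~\cite{CHI} then reached $\alpha<1/3$, which has remained the best range for surfaces~\cite{inauen,IL}. Both $1/3$ and $1/2$ have been proposed as the true threshold, see~\cite{CHI,CDS}. We deduce Theorem~\ref{thm:bounded} from the following statement, in which $f^*e$ is the metric induced by $f$.

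\begin{thm}\label{thm:NK}
There is an absolute constant $\alpha_0>1/3$ with the following property. Let $U\subset\R^2$ be open and bounded, and let $g=H^2|dx|^2$, with $H>0$ smooth on $U$. Let $f_0:U\to\E^3$ be a smooth embedding with $f_0^*e\le(1-\eta)g$ for some constant $\eta>0$. For every continuous $\eps:U\to\,]0,\infty[$ there is a $C^{1,\alpha_0}$ embedding $f:U\to\E^3$ with $f^*e=g$ and $|f-f_0|\le\eps$.
\end{thm}

\noindent
Using isothermal coordinates on a slightly larger disk, this covers every smooth metric on a closed disk, with regularity up to the boundary. So $1/3$ is not the threshold for disks.

\paragraph{Curved wavefronts.}
An iteration whose stages multiply second derivatives by $\Lambda$ and divide the metric defect by $K$ yields the exponent $\log K/\log(K\Lambda^2)$. To pass $1/3$ we show that $K/\Lambda$ can be made arbitrarily large. We first reduce the defect, to any accuracy, to the form $b\,d\theta^2$, where the level lines of $\theta$ are slightly curved. We then corrugate along these lines with a rounded asymmetric sawtooth. Their curvature lets us choose the profile so that the remaining defect is tiny exactly where the surface is sharply bent. A last corrugation, with variable frequency, turns this pointwise gain into a uniform one.

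The first reduction iterates the integration by parts of~\cite{CHI} and the amplitude correction of K\"all\'en~\cite{kallen}, with the smoothing operators of Nash~\cite{nash56}. The passage from a model equation to immersions follows the pattern of~\cite{CHI,IL} and uses the commutator estimate of~\cite{CDS}. The choice of wavefronts and profile, and the last corrugation, appear to be new.

\paragraph{Bounded vs proper.}
Boundedness itself limits the regularity.

\begin{prop}\label{prop:obstruction}
If $\alpha>2/3$, every $C^{1,\alpha}$ isometric immersion $\H^2\to\E^3$ is unbounded.
\end{prop}

\noindent
A smoother embedding must therefore be allowed to reach the sphere at infinity. We compactify $\E^3$ into the closed unit ball by $\iota(y)=y/(1+|y|)$.

\begin{thm}\label{thm:C11}
There exists a proper $C^{1,1}$ isometric embedding $f:\H^2\to\E^3$, smooth outside a locally finite union of arcs. The map $\iota\circ f$ extends to an injective continuous map on $D^2$. Its limit set is a closed curve of Hausdorff dimension~$1$ in the sphere at infinity.
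\end{thm}

\noindent
By Efimov's theorem, $C^{1,1}$ cannot be replaced by $C^2$.

\paragraph{Nets with branch points.}
Theorem~\ref{thm:C11} is proved by gluing pseudospherical pieces along straight lines. This way of creating $C^{1,1}$ branch points is due to Gemmer, Sharon, Shearman and Venkataramani~\cite{GSSV,SV}, who used it on bounded domains. Derfner, Kupferman and Maor~\cite{DKM} extend it locally to variable curvature. Li~\cite{li} obtains a $C^{1,1}$ immersion of a horodisk, and Rozendorn~\cite{rozendorn} complete $C^{1,1}$ surfaces whose curvature is at most $-1$ but is not prescribed. We have found no earlier $C^{1,1}$ isometric immersion of the whole of $\H^2$.

\paragraph{What is left open.}
The optimal H\"older class for embeddings of $\H^2$ is thus $C^{1,1}$. For \emph{bounded} embeddings we only show that the critical exponent lies in $]1/3,2/3]$. We do not compute $\alpha_0$, and our proof gives a value very close to $1/3$. Unlike the embedding of~\cite{BDLTT}, ours come with no description of the Gauss map.

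\section{The general strategy}

We write $|\cdot|$ for Euclidean and operator norms, $\|\cdot\|_j$ for the $C^j$ norm on $\R^2$, $\xi\odot\zeta$ for the symmetric product and $\xi^2=\xi\odot\xi$. Vectors and linear forms are identified. A \emph{field} is a map from $\R^2$ to symmetric bilinear forms.

\subsection{The model problem}

Move a surface with second fundamental form $A$ by $\phi$ along its normal and by $w$ along its tangent plane. To leading order, its metric changes by
\[
Q_A(\phi,w):=d\phi^2-2\phi A+2\sym\nabla w .
\]
Two perturbations are \emph{composed} by the identity
\begin{equation}\label{eq:compose}
Q_A(\phi+\phi',\,w+w'-\phi'\nabla\phi)=Q_A(\phi,w)+Q_{A+\nabla^2\phi}(\phi',w').
\end{equation}

\begin{prop}\label{prop:model}
There is an absolute constant $c_0\in\,]0,1/100]$ such that, for every sequence $(C_j)_{j\ge0}$ and every $\eps>0$, there are $\Lambda\ge1$ and $B$ with the following property. If $A,E$ are smooth fields with $|E-I|\le c_0$ and $\|A\|_j+\|E\|_j\le C_j$ for all $j$, there exist smooth $\phi,w$ with
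\[
|\nabla^2\phi|\le\Lambda,\qquad |Q_A(\phi,w)-E|\le\frac{\eps}{\Lambda},\qquad \|\phi\|_2+\|w\|_2\le B .
\]
\end{prop}

\noindent
We prove this in Sections~\ref{sec:reduction} and~\ref{sec:curved}. Here we derive Theorems~\ref{thm:NK} and~\ref{thm:bounded} from it.

\subsection{Proof of Theorem~\ref{thm:NK}}

\paragraph{Constants.}
Fix a mollifier $\psi\ge0$ supported in the unit disk and put $c=c_0/3$. Apply Proposition~\ref{prop:model} with $c^2/100$ in the role of $\eps$, and with absolute constants $C_j$, determined by $\psi$, that bound the fields $A,E$ defined below. Set
\[
K=25\Lambda/c,\qquad \Theta=K^{3/2}/2 .
\]
The error in Proposition~\ref{prop:model} is then at most $c/(4K)$, and $\Theta\ge K$. Since $\Theta^{1/3}<K^{1/2}$, we can fix $\alpha_0>1/3$ with $\Theta^{\alpha_0}<K^{1/2}$.

The construction depends on a small number $\rho>0$. In this subsection $o(1)$ tends to $0$ with $\rho$, uniformly in the point and the stage. Constants may depend on $K$ and $B$, but not on $\rho$.

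\paragraph{The initial embedding.}
We use the Nash--Kuiper theorem in its fine form~\cite{kuiper},~\cite[\S2.4.9]{gromov}: a smooth strictly short embedding into $\E^3$ of a surface, compact or not, can be approximated within any positive continuous function by $C^1$ isometric embeddings. Applying it to $(1-\rho^2)g$ and smoothing the result, we get a smooth embedding $u_0$ with
\begin{equation}\label{eq:u0}
|u_0-f_0|\le\eps/2,\qquad |g-u_0^*e-\rho^2g|\le\tfrac c4\rho^2H^2 .
\end{equation}
Choose a smooth function $\ell:U\to\,]0,1[$, smaller than the distance to $\partial U$, with
\begin{equation}\label{eq:ell}
|\nabla^j\ell|\le\rho^3\ell^{1-j},\qquad |\nabla^jH|+|\nabla^{j+1}u_0|\le\rho^3H\ell^{-j}\qquad(j=1,2).
\end{equation}
One may take a small multiple of the regularized distance~\cite[Ch.~VI]{stein} from $(x,0)$ to the complement in $\R^3$ of a thin open neighborhood of $U\times\{0\}$. In particular $\ell$ can be taken below any given positive continuous function.

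Stage $q$ works at the scale $\Theta^{-q}$, and only where this scale is below $\ell$. Put $s_q=q+\log_\Theta\ell$. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1/3]$ and to $1$ on $[2/3,\infty[$. Define
\[
\chi_q=\chi(s_q),\qquad \rho_q^2=\rho^2\prod_{i\ge1}\bigl(1-(1-K^{-1})\chi(s_q-i)^2\bigr).
\]
Then $\rho_{q+1}^2=\rho_q^2(1-\chi_q^2+\chi_q^2/K)$, and $K^{-s_q}\le\rho_q^2/\rho^2\le K^{2-s_q}$ where $s_q\ge0$. We build smooth maps $u_q$ such that
\begin{itemize}
\item[$(P_1)$] $u_q=u_0$ on $\{s_q\le1\}$,
\item[$(P_2)$] $|g-u_q^*e-\rho_q^2g|\le c\rho_q^2H^2$,
\item[$(P_3)$] $|\nabla^2(u_q-u_0)|\le c\,\Theta^q\rho_qH$.
\end{itemize}
These properties hold for $q=0$.

\paragraph{One stage.}
Dilate the source and the target by $\Theta^q$, so that the working scale is $1$. On the compact set $\{s_q\ge0\}$, condition~\eqref{eq:ell} gives, for $j=1,2$,
\[
|\nabla^jH|+|\nabla^{j+1}u_0|\le\rho\,\rho_q^2H,\qquad |\nabla^js_q|+|\nabla^j\chi_q|+|\nabla^j\log\rho_q|=o(1).
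\]
Let $v=u_q-u_0$, extended by zero, and $\tilde u=u_0+\psi*v$. Where $\chi_q<1$ we have $\tilde u=u_0$ and $\rho_q=\rho$. The estimates below are made on the support of $\chi_q$. There $\tilde u-u_q$, $\nabla(\tilde u-u_q)$, $\nabla^2\tilde u$ and $\nabla^3\tilde u$ are $O(\rho_qH)$.

Let $\bn_q$ and $\tilde\bn$ be the unit normals of $u_q$ and $\tilde u$. They differ by $O(\rho_q)$ and vary by $O(\rho_q)$ over unit disks. So the second fundamental form of $\tilde u$ is $\rho_qH(A+o(1))$, where
\[
A:=\psi*\bigl(\langle\nabla^2v,\bn_q\rangle/(\rho_qH)\bigr).
\]
The field $A$ vanishes where $\chi_q<1$. Next put
\[
\Gamma(y,z)=\frac{(g-u_q^*e)(y)+\frac12\,(\nabla u_q(y)-\nabla u_q(z))^T(\nabla u_q(y)-\nabla u_q(z))}{(\rho_qH)^2(y)}
\]
if $s_q(y)\ge1/4$, and $\Gamma=I$ otherwise. For $|y-z|\le2$ we have $|\Gamma-I|\le2c$, by $(P_2)$ and $(P_3)$. Hence
\[
E(x):=\iint\psi(x-y)\psi(x-z)\,\Gamma(y,z)\,dy\,dz-K^{-1}I
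\]
satisfies $|E-I|\le c_0$. The derivatives of $A$ and $E$ of each order are bounded by absolute constants. Since $\nabla\tilde u=\psi*\nabla u_q+o(\rho_q^2H)$ and $g=\psi*g+o(\rho_q^2H^2)$, expanding the square in $\Gamma$ gives
\begin{equation}\label{eq:defect}
g-\tilde u^*e-K^{-1}\rho_q^2g=\rho_q^2H^2\,(E+o(1)).
\end{equation}

Let $\phi,w$ be given by Proposition~\ref{prop:model}. With $T=\nabla\tilde u\,(\tilde u^*e)^{-1}$, set
\[
u_{q+1}=\tilde u+\chi_q\rho_qH\,\phi\,\tilde\bn+(\chi_q\rho_qH)^2\,Tw .
\]
Property $(P_1)$ is clear. The first two derivatives of $\tilde\bn$ and of $HT$ are $O(\rho_q)$, and $\nabla\tilde u^TT=I$. As $\chi_qA=\chi_q^2A$, we obtain
\[
u_{q+1}^*e=\tilde u^*e+\rho_q^2H^2\bigl(\chi_q^2\,Q_A(\phi,w)+o(1)\bigr).
\]
Together with~\eqref{eq:u0} and~\eqref{eq:defect}, this yields
\[
|g-u_{q+1}^*e-\rho_{q+1}^2g|\le\Bigl(\frac c4(1-\chi_q^2)+\frac{c}{4K}\chi_q^2+o(1)\Bigr)\rho_q^2H^2\le c\rho_{q+1}^2H^2,
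\]
which is $(P_2)$. Finally $c\,\Theta K^{-1/2}\ge12\Lambda$, so that
\[
|\nabla^2(u_{q+1}-u_0)|\le(c+\Lambda+o(1))\rho_qH\le c\,\Theta\rho_{q+1}H,
\]
which is $(P_3)$ in the dilated units.

\paragraph{The limit map.}
In the original units, $u_{q+1}-u_q$ vanishes where $\Theta^{-q}\ge\ell$, and
\[
|\nabla^j(u_{q+1}-u_q)|\le C\rho_qH\,\Theta^{q(j-1)}\qquad(j=0,1,2).
\]
On a compact set $\rho_q=O(K^{-q/2})$, so by interpolation the $C^{1,\alpha_0}$ norms of the increments are $O(K^{-q/2}\Theta^{q\alpha_0})$. The limit $f$ is therefore $C^{1,\alpha_0}$. It is isometric by $(P_2)$, and
\[
|f-u_0|\le C\rho H\ell,\qquad |\nabla f-\nabla u_0|\le C\rho H\le H/8 .
\]
Choose a continuous $r>0$ such that $|\nabla u_0-\nabla u_0(x)|\le H(x)/4$ and $H\le2H(x)$ on the disk $B_x\subset U$ of center $x$ and radius $r(x)$. Since $u_0$ is an embedding, $m(x)=\inf_{y\notin B_x}|u_0(y)-u_0(x)|$ is bounded below on compact sets. We may assume $\ell$ so small that $|f-u_0|\le\min(\eps/2,m/4)$. Then
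\[
|f(x)-f(y)|\ge\tfrac12|u_0(x)-u_0(y)|\qquad\text{for all }x,y\in U.
\]
Indeed, this follows from the bounds on the gradients if $y\in B_x$ or $x\in B_y$, and from the bound by $m/4$ otherwise. So $f$ is an embedding.\qed

\subsection{Proof of Theorem~\ref{thm:bounded}}

Write $d(x)=1-|x|$. Choose a positive nondecreasing function $\sigma\le1$ such that $\omega(t)\ge2t/d$ whenever $t\le\sigma(d)$. Apply Theorem~\ref{thm:NK} to $g=h$, to the inclusion $f_0$, and to a continuous function
\[
0<\eps(x)\le\min\bigl(d(x)/2,\ \omega(\sigma(d(x)/2))\bigr).
\]
The resulting embedding avoids the unit circle and extends continuously by the identity on it. So the extension is injective.

Let $x,y$ be interior points with $d(y)\le d(x)=:2d$, and let $t=|x-y|$. We always have $|f(x)-f(y)|\le t+\eps(x)+\eps(y)$. This is at most $3t$ if $t\ge d$, and at most $t+2\omega(t)$ if $t>\sigma(d)$. In the remaining case $|df|\le2/d$ on the segment $[x,y]$, so $|f(x)-f(y)|\le2t/d\le\omega(t)$. Since $t=O(\omega(t))$, the theorem follows.\qed

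\section{Reduction to one wavefront form}\label{sec:reduction}

\subsection{Two straight corrugations}

Let $\xi_1,\xi_2=(\sqrt3/2,\pm1/2)$, so that $I=\frac23(\xi_1^2+\xi_2^2+dx_2^2)$. We fix $c_0$ so that, if $|E-I|\le2c_0$ and $|d\theta-dx_2|\le c_0$, the coordinates of $E$ in the basis $(\xi_1^2,\xi_2^2,d\theta^2)$ lie in $[0.6,0.7]$. The next lemma adapts the method of~\cite{CHI} to a nonconstant form $d\theta$.

\begin{lem}\label{lem:two}
Let $0<\delta\le1\le t$. Suppose that $|d\theta-dx_2|\le c_0$, $|E-\delta I|\le2c_0\delta$ and
\[
\|d\theta\|_j+\delta^{-1}\|E\|_j+t^{-1}\|A\|_j\le C_jt^j\qquad\text{for all }j.
\]
If $\lambda/t$ is large enough, there are smooth $\phi,w,b$ such that, for all $j$,
\begin{gather*}
\|Q_A(\phi,w)+b\,d\theta^2-E\|_j\le C_j'\,(t/\lambda)^{100}\lambda^j,\\
\lambda\|\phi\|_j+\lambda\|w\|_j+\|b\|_j\le C_j'\,\delta^{1/2}\lambda^j .
\end{gather*}
The threshold and the $C'_j$ depend only on $(C_j)$. The function $\phi$ and its bounds do not depend on $A$. If $\delta=1$ and $\theta=x_2$, then $1/2\le b\le1$.
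\end{lem}

\begin{proof}
After a dilation, $t=1$. Call a quantity \emph{slow} if each of its derivatives, including the one of order zero, is bounded independently of $\lambda$ and $\delta$. Write $O_s(\eta)$ for $\eta$ times a slow quantity. Let $k_1=\xi_1$ and $k_2=M\xi_2$, where $M$ is a large absolute constant.

We first find $a_1,a_2=O_s(\delta^{1/2})$ and $b_0=O_s(\delta)$ with
\begin{equation}\label{eq:kallen}
\sum_{i=1,2}\Bigl(a_i^2\xi_i^2+\frac{da_i^2}{\lambda^2|k_i|^2}\Bigr)+b_0\,d\theta^2=E+O_s(\lambda^{-100}),
\end{equation}
where $da_i^2=da_i\odot da_i$. Start with the coordinates $(a_1^2,a_2^2,b_0)$ of $E$. Subtract from $E$ the gradient terms of the current approximation, take coordinates again, and repeat. The numbers $a_i^2/\delta$ and $b_0/\delta$ stay within $O(\lambda^{-2})$ of $[0.6,0.7]$. Each round gains a factor $\lambda^{-2}$, so fifty rounds suffice. Put
\begin{equation}\label{eq:phi}
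\phi=\sqrt2\sum_{i=1,2}\frac{a_i}{\lambda|k_i|}\sin(\lambda k_i\cdot x).
\end{equation}
Then $d\phi^2-2\phi A$ is the sum over $i$ in~\eqref{eq:kallen} plus $\sum_kS_ke^{i\lambda k\cdot x}$. Here $S_k=O_s(\delta^{1/2})$, and $k$ ranges over $\pm k_i$, $\pm2k_i$, $\pm k_1\pm k_2$. For each such $k$ we have $|d\theta(k^\perp)|\ge|k|/2$. So any form $S$ decomposes linearly as
\[
S=2k\odot z+\beta\,d\theta^2,\qquad \beta=S(k^\perp,k^\perp)/d\theta(k^\perp)^2,
\]
and
\[
Se^{i\lambda k\cdot x}=2\sym\nabla\Bigl(\frac{z\,e^{i\lambda k\cdot x}}{i\lambda}\Bigr)+\beta e^{i\lambda k\cdot x}d\theta^2-\frac{2\sym\nabla z}{i\lambda}\,e^{i\lambda k\cdot x}.
\]
Apply this to $S_k$, then to the last term, and so on, a hundred times. Subtract the symmetric gradients by the choice of $w$, and subtract the coefficients of $d\theta^2$ from $b_0$ to define $b$. The estimates follow.

Now let $\delta=1$ and $\theta=x_2$. Up to $O(1/\lambda)$, the form $S_k$ is $0$ for $k=\pm k_i$, is $\frac12a_i^2\xi_i^2$ for $k=\pm2k_i$, and is $a_1a_2\,\xi_1\odot\xi_2$ for $k=\pm k_1\pm k_2$. The corresponding $\beta$ vanishes in the first two cases and is at most $C/M$, with $C$ absolute, in the third. This gives the bounds on $b$.
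\end{proof}

\subsection{The choice of the wavefronts}

Given $\theta$, we denote by $\tau$ the vector field with $d\theta(\tau)=0$ and $dx_1(\tau)=1$. The function $\kappa=\nabla^2\theta(\tau,\tau)$ measures the curvature of the wavefronts.

\begin{prop}\label{prop:reduction}
Let $A,E,\eps$ be as in Proposition~\ref{prop:model}. There are a constant $P\ge1$, a smooth $\theta$ with $|d\theta-dx_2|\le c_0$ and $\|d\theta\|_j<\infty$ for all $j$, and functions $\phi_*,b_*$ of finite $C^5$ norm with $1/4\le b_*\le2$, such that:
\begin{itemize}
\item[(i)] at every point, $a_*:=(A+\nabla^2\phi_*)(\tau,\tau)$ satisfies $|a_*|\le\eps/400$ or $|a_*|\le P|\kappa|$;
\item[(ii)] for every bounded Lipschitz field $S$ there are numbers $\nu_n\to\infty$ and smooth $\phi_n,w_n,b_n$ with bounded derivatives, such that $(\phi_n,b_n)\to(\phi_*,b_*)$ in $C^5$ and, uniformly,
\[
E-Q_A(\phi_n,w_n)=b_n\,d\theta^2+\nu_n^{-1}S+o(\nu_n^{-1}).
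\]
\end{itemize}
The numbers $P$ and $\nu_n$, all bounds and all rates depend only on $(C_j)$, $\eps$ and the Lipschitz norm of $S$.
\end{prop}

\begin{proof}
Let $\mu$ be large, and put $\mu_0=\mu$, $\mu_{n+1}=\mu_n^2$, $\delta_n=\mu_n^{-24}$. Constants below do not depend on $\mu$ or $n$. Apply Lemma~\ref{lem:two} to $E-\delta_0I$, with $t=\delta=1$, $\theta=x_2$ and $\lambda=\mu$. Call the result $(\phi^0,w^0,b^0)$.

\emph{The wavefronts.} By~\eqref{eq:phi}, $a^0:=A_{11}+\partial_{11}\phi^0=\mu T+O(1)$, where $T$ is a combination of the $\sin(\mu k_i\cdot x)$ with slow coefficients bounded away from zero. Write $T^2=m+\sum_km_ke^{i\mu k\cdot x}$, where $m$ is slow and bounded below, and put
\[
\zeta=\phi^0+\sum_k\frac{A_{11}\,m_k}{m\,\mu^2\,dx_1(k)^2}\,e^{i\mu k\cdot x}.
\]
Then $\|d\zeta\|_j\le C_j'\mu^j$ and
\[
\partial_{11}\zeta=a^0-\frac{A_{11}T^2}{m}+O(1/\mu)=\Bigl(1-\frac{A_{11}T}{m\mu}\Bigr)a^0+O(1/\mu).
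\]
We take $\theta=x_2+\mu^{-25}\zeta$. Since $\tau=(1,0)+O(\mu^{-25})$, we get
\begin{equation}\label{eq:kappa}
\mu^{25}|\kappa|\ge\tfrac12|a^0|-O(1/\mu).
\end{equation}

\emph{The iteration.} We construct $(\phi^n,w^n,b^n)$ so that $R_n:=E-Q_A(\phi^n,w^n)-b^nd\theta^2$ satisfies
\begin{equation}\label{eq:Rn}
\|R_n-\delta_nI\|_0\le\delta_n\mu_n^{-1/4},\qquad \|R_n-\delta_nI\|_{50}\le\delta_n\mu_n^{50}.
\end{equation}
This holds for $n=0$, because $\|R_0-\delta_0I\|_j=O(\mu^{j-25})$. Let $\mathcal S_t$ be the convolution with $t^2\Psi(tx)$, where $\hat\Psi$ is smooth, compactly supported and equal to $1$ near $0$. It preserves constants, and
\[
\|\mathcal S_tR\|_j\le C_j'\,t^j\|R\|_0\quad(j\ge0),\qquad \|R-\mathcal S_tR\|_j\le Ct^{j-50}\|R\|_{50}\quad(j\le50).
\]
Apply Lemma~\ref{lem:two} to the fields $\mathcal S_tR_n-\delta_{n+1}I$ and $A+\nabla^2\phi^n$, with
\[
\delta=\delta_n,\qquad t=\mu_n^{3/2},\qquad \lambda=\mu_{n+1}.
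\]
Compose the result with $(\phi^n,w^n)$ by~\eqref{eq:compose}, and add the new $b$ to $b^n$. The lemma applies with constants independent of $n$. Indeed, its bounds on $\phi$ do not involve $A$, and summing them over the previous steps gives $\|A+\nabla^2\phi^n\|_j\le C''_j\mu_n^{j+1}$.

The field $R_{n+1}-\delta_{n+1}I$ is the sum of $R_n-\mathcal S_tR_n$ and of the error in the lemma. Its $C^0$ norm is $O(\mu_n^{-49})$ and its $C^{50}$ norm is $O(\mu_n^{50})$. The bounds required by~\eqref{eq:Rn} are $\mu_n^{-48.5}$ and $\mu_n^{52}$, so the induction proceeds.

The increments of $\phi^n$ and $b^n$ have $C^5$ norm $O(\delta_n^{1/2}\mu_{n+1}^5)=O(\mu_n^{-2})$. Let $\phi_*,b_*$ be the limits. Then $1/4\le b_*\le2$ and $a_*=a^0+O(1/\mu)$. For large $\mu$, inequality~\eqref{eq:kappa} gives (i) with $P=4\mu^{25}$.

For (ii), stop at a large index $n$ and perform one last step with $\delta_{n+1}\mathcal S_tS$ in place of $\delta_{n+1}I$. The remainder is $\delta_{n+1}(S+o(1))$, and we take $\nu_n=1/\delta_{n+1}$.
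\end{proof}

\section{The corrugation process along curved wavefronts}\label{sec:curved}

\subsection{The family of loops}

In the next lemma, $p$ is the slope of the corrugation and $y$ is the defect it leaves along the wavefronts. The point is the last inequality.

\begin{lem}\label{lem:loops}
Let $\eps>0$ and $P\ge1$. Let $\mathcal P\subset\R^2$ be a compact set of pairs $(\kappa,a)$, each satisfying $|a|\le\eps/200$ or $|a|\le P|\kappa|$. There are smooth functions $p$ and $y>0$ of $(\kappa,a,t)$, defined for $(\kappa,a)$ near $\mathcal P$ and $t\in\R/\Z$, such that
\[
\int_0^1p\,dt=0,\qquad \int_0^1p^2dt=1,\qquad \partial_ty=\kappa(p^2-1)+2ap,\qquad y\,|\partial_tp|<\eps .
\]
\end{lem}

\begin{proof}
Let $R=2P+4$ and $\gamma(s)=R\sin(s/R)$, for $s\in\R/2\pi R\Z$. We look for $p$ as a reparametrization of $\gamma$. Put $\mathcal Q(z)=\kappa(z^2-1)+2az$ and $q=\mathcal Q\circ\gamma$. Call a pair $(m,y)$ of smooth positive periodic functions of $s$ \emph{admissible} if
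\[
y'=qm,\qquad y<\eps m .
\]
Call it \emph{balanced} if moreover $\int m=1$ and $\int\gamma m=\int(\gamma^2-1)m=0$. A balanced pair gives a solution through the change of variable $t=\int_0^sm$, since $|\gamma'|\le1$.

It suffices to find a balanced pair for each $(\kappa,a)\in\mathcal P$. Indeed, the same $m$ then satisfies $\int qm=0$ for all parameters. Keeping $m$ and $y(0)$ fixed gives balanced pairs that depend smoothly on nearby parameters. The conditions are convex in $(m,y)$, so a partition of unity completes the proof. We may also ignore the condition $\int m=1$, which is obtained by scaling the pair.

If $\kappa=a=0$, take an even $m$ with the required second moment and a small constant $y$. Otherwise we use two operations.

\emph{Starting.} If $n\ge2/\eps$ and $\int qn=0$, then $y=C\exp\int^sqn$ and $m=ny$ form an admissible pair. Such an $n$ exists as soon as $q$ changes sign.

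\emph{Pausing.} Let $z\in\,]-R,R[$ be a simple root of $\mathcal Q$. There are bump functions $\beta\ge0$ of mass $1$, with $\int q\beta=0$, and with arbitrarily small support near a point where $\gamma=z$. Adding $N\beta$ to $m$, with $N\ge0$ bounded, changes $y$ arbitrarily little, so the pair stays admissible. This adds $N(z+o(1))$ to $\int\gamma m$ and $N(z^2-1+o(1))$ to $\int(\gamma^2-1)m$.

Suppose first that $\kappa\neq0$ and $|a|\le P|\kappa|$. The two roots of $\mathcal Q$ have opposite signs and lie in $]-R,R[$. Start with any admissible pair and pause at one of the roots to obtain $\int\gamma m=0$. As $\int qm=0$ and $\kappa\ne0$, we also have $\int(\gamma^2-1)m=0$.

In the remaining case $|\kappa|<|a|\le\eps/200$. Then $\mathcal Q$ has a simple root in $]-1,1[$, has the sign of $az$ for $1\le|z|\le2$, and satisfies $|\mathcal Q|\le7|a|$ on $[-2,2]$. It is enough to find an admissible pair with $\int(\gamma^2-1)m>0$. Pausing at the root then brings this integral to $0$, and $\int\gamma m=0$ follows from $\int qm=0$ and $a\ne0$.

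Take consecutive intervals $I_1,I_2,I_3$ over which $\gamma$ crosses $[-2,2]$ monotonically, with $\gamma^2\le2$ exactly on $I_2$, $q>0$ on $I_1$ and $q<0$ on $I_3$. The length of $I_2$ is less than $3$. Start with $n=2/\eps+N_1\beta_1+N_3\beta_3$, where $\beta_i$ is a bump in $I_i$, and let $N_1,N_3\to\infty$ subject to $\int qn=0$. Normalize $y=1$ at the end of $I_1$. Outside the three intervals, $y$ and $m$ tend to $0$. On $I_2$ we have $y\le2$, so $\int_{I_2}m\le12/\eps$. On $I_1$,
\[
\int_{I_1}m\ \ge\ \frac1{7|a|}\int_{I_1}y'=\frac{1-o(1)}{7|a|}\ \ge\ \frac{28-o(1)}{\eps}.
\]
Since $\gamma^2-1\ge1$ on $I_1\cup I_3$ and $\gamma^2-1\ge-1$ everywhere, $\int(\gamma^2-1)m$ is eventually positive.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}

Take $\theta,\phi_*,b_*,P$ from Proposition~\ref{prop:reduction}. The pairs $(\kappa b_*,a_*\sqrt{b_*})$ lie in a compact set, depending only on $(C_j)$ and $\eps$, to which Lemma~\ref{lem:loops} applies with $2P$ in place of $P$. Denote its loops by $\mathsf p,\mathsf y$.

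\paragraph{The main corrugation.}
Let $(\bar A,b)$ be close to $(A+\nabla^2\phi_*,b_*)$, and let $a=\bar A(\tau,\tau)$. Define the following functions of $(x,t)\in\R^2\times\R/\Z$:
\begin{gather*}
p=\sqrt b\;\mathsf p(\kappa b,a\sqrt b,t),\qquad y=\mathsf y(\kappa b,a\sqrt b,t),\qquad F=\int_0^tp,\qquad W=\frac12\int_0^t(b-p^2),\\
G=2\,d\theta\odot(p\,d_xF+d_xW)+2W\nabla^2\theta-2F\bar A .
\end{gather*}
By Lemma~\ref{lem:loops}, $y|\partial_tp|\le2\eps$ and
\[
\partial_tG(\tau,\tau)=\kappa(b-p^2)-2ap=-\partial_ty .
\]
Let $S(x)$ be the mean over $t$ of $G+y\,dx_1^2$. The form $G+y\,dx_1^2-S$ has zero mean and vanishes on $(\tau,\tau)$. It therefore equals $-2\,d\theta\odot\partial_tZ$ for a periodic vector $Z(x,t)$ of zero mean. For large $\nu$ put
\[
\phi'=\nu^{-1}F(x,\nu\theta),\qquad w'=\nu^{-1}W(x,\nu\theta)\nabla\theta+\nu^{-2}Z(x,\nu\theta).
\]
From now on, functions of $t$ are evaluated at $t=\nu\theta(x)$. Differentiating gives
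\begin{align*}
Q_{\bar A}(\phi',w')&=b\,d\theta^2+\nu^{-1}(G+2\,d\theta\odot\partial_tZ)+O(\nu^{-2})\\
&=b\,d\theta^2+\nu^{-1}(S-y\,dx_1^2)+O(\nu^{-2}),\\
\nabla^2\phi'&=\nu\,\partial_tp\;d\theta^2+O(1),
\end{align*}
uniformly for $\bar A$ and $b$ bounded in $C^3$.

Let $S_*$ be the field $S$ associated with $(A+\nabla^2\phi_*,b_*)$. Apply Proposition~\ref{prop:reduction}(ii) to $S_*$, and perform the corrugation above with $\bar A=A+\nabla^2\phi_n$, $b=b_n$ and $\nu=\nu_n$. Then $S\to S_*$ uniformly as $n\to\infty$. The defect left after composing the two perturbations is thus
\begin{equation}\label{eq:left}
E-Q_A(\phi_n,w_n)-Q_{\bar A}(\phi',w')=\nu^{-1}y\,dx_1^2+o(\nu^{-1}).
\end{equation}

\paragraph{The last corrugation.}
Let $M\ge1$ bound $|\partial_tp|$ for all $n$. Below, $C$ denotes absolute constants, while $O$ and $o$ refer to $n\to\infty$ and may depend on $(C_j)$ and $\eps$.

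Choose a smooth $\chi$ supported in $[1/4,4]$ with $\sum_{j\in\Z}\chi(4^jy)^2=1$ for $y>0$. Put
\[
a_j=\sqrt y\,\chi(4^jy),\qquad \lambda_j=2^jM\nu^{3/2},\qquad \phi''=\sqrt{\frac2\nu}\,\sum_j\frac{a_j}{\lambda_j}\sin(\lambda_jx_1).
\]
Since $y$ stays in a compact subset of $]0,\infty[$, only a fixed finite set of indices occurs, and $\nabla^ia_j=O(\nu^i)$ for $i\le2$. At each point at most two of the $a_j$ are nonzero, and these satisfy $1/2\le2^j\sqrt y\le2$. Hence
\[
|\phi''|\le\frac{Cy}{M\nu^2},\qquad |\nabla^2\phi''|\le CM\nu+O(\nu^{1/2}).
\]
Moreover
\[
(d\phi'')^2=\nu^{-1}\Bigl(y+\sum_\lambda c_\lambda\cos(\lambda x_1)\Bigr)dx_1^2+O(\nu^{-3/2}),
\]
where $\lambda$ ranges over the nonzero numbers $|\lambda_i\pm\lambda_j|$. Thus $1/\lambda=O(\nu^{-3/2})$, $c_\lambda=O(1)$ and $\nabla c_\lambda=O(\nu)$. The vector field $w''=-\sum_\lambda(2\nu\lambda)^{-1}c_\lambda\sin(\lambda x_1)\nabla x_1$ cancels the oscillating terms up to $O(\nu^{-3/2})$. The term that involves the second fundamental form satisfies
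\[
|2\phi''(\bar A+\nabla^2\phi')|\le\frac{C\,y|\partial_tp|}{M\nu}+O(\nu^{-2})\le\frac{C\eps}{M\nu}+O(\nu^{-2}).
\]
So $Q_{\bar A+\nabla^2\phi'}(\phi'',w'')$ cancels~\eqref{eq:left} up to $C\eps/(M\nu)+o(1/\nu)$.

Fix a large $n$ and compose the three perturbations by~\eqref{eq:compose}. The result $(\phi,w)$ satisfies
\[
|\nabla^2\phi|\le CM\nu=:\Lambda,\qquad |Q_A(\phi,w)-E|\le C'\eps/\Lambda,
\]
with $C'$ absolute. The index $n$, the number $\Lambda$ and the $C^2$ bounds depend only on $(C_j)$ and $\eps$. Replacing $\eps$ by $\eps/C'$ ends the proof.\qed

\section{Proof of Theorem~\ref{thm:C11}}

This section is independent of the previous ones. Here $\nabla$ is the connection of $\H^2$.

\subsection{Nets}

A map on the quadrant $[0,\infty[^2$ is \emph{piecewise smooth} if it is smooth on each closed piece of a subdivision by finitely many lines $u=\mathrm{const}$ and $v=\mathrm{const}$. Along these lines, inequalities are meant for all one-sided values. A \emph{net} is a continuous piecewise smooth map $p:[0,\infty[^2\to\H^2$ with
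\[
|p_u|=|p_v|=1,\qquad \nabla_vp_u=\nabla_up_v=0 .
\]
Its first and second \emph{sides} are $p(\cdot,0)$ and $p(0,\cdot)$. We give $T\H^2\oplus\R$ its natural connection and cross product. The following lemma is the classical description of pseudospherical surfaces by their asymptotic lines.

\begin{lem}\label{lem:net}
Two piecewise smooth unit speed curves with the same origin are the sides of a unique net $p$. Given a sign $\varsigma=\pm1$ and initial values at $(0,0)$, there are a unique map $X$ into $\E^3$ and a unique field of direct isometries $\Phi:T_p\H^2\oplus\R\to\E^3$, continuous and piecewise smooth, such that $dX=\Phi\,dp$ and
\[
\partial_u(\Phi Y)=\Phi(\nabla_uY+\varsigma\,p_u\times Y),\qquad \partial_v(\Phi Y)=\Phi(\nabla_vY-\varsigma\,p_v\times Y)
\]
for every vector field $Y$ along $p$. On $[0,u]\times[0,v]$, the maps $p,X,\Phi$ depend only on the data in this rectangle.
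\end{lem}

\begin{proof}
Write $h=dt^2+e^{2t}dy^2$, and let $\alpha,\beta$ be the angles from $\partial_t$ to $p_u,p_v$. The equations of a net read $\alpha_v=-\sin\beta$ and $\beta_u=-\sin\alpha$, with $\alpha(u,0)$ and $\beta(0,v)$ given. Picard iteration provides a unique global solution, which is piecewise smooth. The forms
\[
dt=\cos\alpha\,du+\cos\beta\,dv,\qquad dy=e^{-t}(\sin\alpha\,du+\sin\beta\,dv)
\]
are then closed, and they define $p$. Since the curvature is $-1$, we have $[\nabla_u,\nabla_v]Y=(p_u\times p_v)\times Y$. So the operators $\nabla_u+\varsigma p_u\times$ and $\nabla_v-\varsigma p_v\times$ commute, which gives $\Phi$. Finally $\partial_u(\Phi p_v)=\varsigma\Phi(p_u\times p_v)=\partial_v(\Phi p_u)$, which gives $X$.
\end{proof}

\noindent
Along a geodesic part of a side, $X$ follows a straight line. The frame $\Phi$ turns about this line at the rate $\varsigma$ on the first side and $-\varsigma$ on the second. This gives a \emph{gluing rule}. Suppose that two nets of opposite signs share a geodesic ray, on the second side of one and the first side of the other. If their pairs $(X,\Phi)$ agree at the origin of the ray, they agree along all of it.

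\subsection{Cells}

Let $(r,\vartheta)$ be polar coordinates about a point $o$, with orthonormal frame $(e_1,e_2)$. We describe a net by the angles $a,b$ such that
\[
p_u=\cos a\,e_1-\sin a\,e_2,\qquad p_v=\cos b\,e_1+\sin b\,e_2 .
\]

\begin{defn}\label{def:cell}
A \emph{cell} of center $o$, radius $r_0\ge0$ and aperture $w>0$ is a net, with a sign and a pair $(X,\Phi)$, that has the following properties for some $\bar a\ge0$.
\begin{itemize}
\item The first side is an initial arc followed by the ray $\{\vartheta=0,\ r\ge r_0\}$. The second is an initial arc followed by the ray $\{\vartheta=w,\ r\ge r_0\}$.
\item If $r_0=0$ there are no initial arcs, and the cell is called a \emph{fan}. If $r_0>0$, the initial arcs lie in $\{r>0,\ |\vartheta|<\pi/2\}$. We then require $0\le a\le\bar a$ on the first, $0\le b\le\bar a$ on the second, and $a+b>0$ at the corner $(0,0)$.
\item $\bar a+w\cosh(3r_0+2)<\pi/4$.
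\end{itemize}
Its \emph{sector} is $\Sigma=\{r_0\le r\le r_0+\frac18,\ 0\le\vartheta\le w\}$.
\end{defn}

\begin{lem}\label{lem:cell}
Consider a cell, and let $T=\{u,v\ge0,\ u+v\le2r_0+2\}$.
\begin{itemize}
\item[(i)] On $T$ minus the corner, $0\le a,b\le\bar a+w\cosh(3r_0+2)$. Moreover $a>0$ for $v>0$, and $b>0$ for $u>0$.
\item[(ii)] The net is injective on $\Delta=T\cap\{r\le r_0+\frac18\}$, and $\Sigma\subset p(\Delta)$. The map $f=X\circ(p|_\Delta)^{-1}$ is a $C^{1,1}$ isometric immersion of $\Sigma$, smooth outside finitely many arcs, and $df$ is the restriction of $\Phi$.
\item[(iii)] Put $\bd=df(e_1)$, $\bt=df(e_2)$ and $\bn=\bd\wedge\bt$. This frame turns at speed at most $2$ along the radii, and
\[
\partial_\vartheta\bd=\cosh r\;\bt+m\sinh r\;\bn\qquad\text{with }|m|\le1 .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\varphi=a+b$ be the angle from $p_u$ to $p_v$. The vector field $\sinh r\,e_1$ is smooth, and its covariant derivative is $\cosh r\,\mathrm{Id}$. Hence
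\[
\partial_v(e^{ia}\sinh r)=e^{i\varphi}\cosh r=\partial_u(e^{ib}\sinh r).
\]
Suppose that $0<\varphi<\pi/2$ on $\{u+v<l\}$, where $l\le2r_0+2$. This is true for small $l$. Integrating from the sides shows that, on $\{0<u+v\le l\}$, we have $r>0$ and $a,b\in[0,\pi/2[$, with the strict positivity stated in (i). Therefore $\partial_u\vartheta\le0\le\partial_v\vartheta$, and $0\le\vartheta\le w$. The equations of a net give
\[
\partial_va=\cosh r\,\partial_v\vartheta,\qquad \partial_ub=-\cosh r\,\partial_u\vartheta,
\]
and $r\le3r_0+2$. This proves the upper bound in (i). Consequently $0<\varphi<\pi/2$ on the closed triangle, and then on a slightly larger one. So (i) holds on all of $T$.

We have $r_u,r_v\ge1/2$, so $r\ge r_0+1$ on the hypotenuse of $T$. The level sets of $r$ in $\Delta$, other than the corner, are thus arcs joining the two axes. Along them $\vartheta$ is strictly monotone, since $\sin\varphi>0$. Those of level at least $r_0$ go from $\vartheta=0$ to $\vartheta=w$. The Jacobian $\sin\varphi$ is bounded below on $\Delta$, so $\Phi\circ p^{-1}$ is Lipschitz on $\Sigma$. This proves (ii).

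Let $\sigma$ be the linear map with $\sigma p_u=\varsigma p_u$ and $\sigma p_v=-\varsigma p_v$. The derivative of $\Phi Y$ along a vector $V$ is $\Phi(\nabla_VY+\sigma V\times Y)$. Expressing $e_1,e_2$ in the basis $(p_u,p_v)$, and using $0\le a,b<\pi/4$, we find
\[
|\sigma e_1|\le\frac{\sin a+\sin b}{\sin(a+b)}\le2,\qquad |\langle\sigma e_2,e_2\rangle|=\frac{|\sin(a-b)|}{\sin(a+b)}\le1 .
\]
This is (iii).
\end{proof}

\subsection{Adding a layer of cells}

A \emph{stage} consists of a compact convex set $\Omega'\subset\H^2$, its closed $\frac18$-neighborhood $\Omega$, and a $C^{1,1}$ isometric immersion $f:\Omega\to\E^3$. We require that the collar between $\partial\Omega'$ and $\partial\Omega$ be tiled by the sectors of finitely many cells, with radii normal to $\partial\Omega$ and alternating signs, and that $f$ be given on each sector by Lemma~\ref{lem:cell}. For instance, let $\Omega'$ be a point, and surround it by $2N$ fans of aperture $\pi/N$ with the same initial values. By the gluing rule this is a stage for large $N$. We call it the \emph{first stage}.

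Given a stage, we build a new one $(\Omega'_+,\Omega_+,f_+)$. The construction depends on a small $\delta>0$, and on $\eta>0$ chosen small in terms of $\delta$.

\paragraph{New cells.}
Cut the outer arc of each sector into arcs of length at most $\delta$. The endpoints of all these arcs are the \emph{vertices}. Consider one arc, with endpoints $P_1=p(u_1,v_1)$ and $P_2=p(u_2,v_2)$, where $u_2<u_1$ and $v_1<v_2$. Extend the radius through its midpoint by a length $\eta$ beyond the center $o$, and call the endpoint $o'$. The points $P_1$ and $P_2$ are equidistant from $o'$.

The new cell has center $o'$ and corner $p(u_2,v_1)$. Its first side follows $p(\cdot,v_1)$ up to $P_1$, and then the ray from $o'$ through $P_1$. Its second side follows $p(u_2,\cdot)$ up to $P_2$, and then the ray from $o'$ through $P_2$. It inherits the sign of the old cell, and the values of $(X,\Phi)$ at the corner.

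Let us check Definition~\ref{def:cell}. As $\eta\to0$, the new angles $a',b'$ on the initial arcs tend uniformly to $a,b$, and $a'+b'=a+b$. If $v_1>0$, then $a$ is bounded below on the first initial arc, so $a'>0$. If $v_1=0$, that arc lies on the ray $\vartheta=0$, where $a=0$. As $o'$ lies in the half-plane $-\pi<\vartheta<0$, we again have $a'>0$. The argument for $b'$ is symmetric. The last condition holds for small $\delta$, because the maximum of the old angles is less than $\pi/4$, the new radii are bounded, and the new apertures are $O(\delta)$.

\paragraph{New fans.}
Replace each arc $P_1P_2$ by the slightly flatter arc of center $o'$. This defines a set $\Omega'_+\subset\Omega$. It is convex, with a corner at each vertex, and it contains the $\frac1{16}$-neighborhood of $\Omega'$. Let $\Omega_+$ be its $\frac18$-neighborhood.

The new sectors leave a small angular gap at each vertex $P$. If the two adjacent new cells have the same sign, fill the gap with one fan of the opposite sign. Otherwise fill it with two fans, so that signs alternate. The fans take their initial values from $f(P)$ and $df_P$.

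\paragraph{Gluing.}
On the rectangle $[u_2,u_1]\times[v_1,v_2]$, which lies in the old triangle $T$, the old and new triples $(p,X,\Phi)$ coincide by Lemma~\ref{lem:net}, up to a translation of the parameters. Since the new radial coordinate increases with $u$ and $v$, the inner arc of the new sector is parametrized by points of this rectangle. So the new immersion agrees with $f$ to first order along that arc. Adjacent new sectors agree to first order by the gluing rule. Setting $f_+=f$ on $\Omega'_+$, we obtain a stage.

\subsection{Embedded nature of the limit map}

The \emph{ruled extension} $F:\H^2\to\E^3$ of a stage equals $f$ on $\Omega$. At distance $\lambda$ along the outer normal of $\partial\Omega$ at $z$, it equals $f(z)+\lambda\bd(z)$. The map $\iota\circ F$ extends continuously to $\bar F:D^2\to\R^3$, with the value $\bd(z)$ at the ideal endpoint of that normal. We call the stage \emph{embedded} if $\bar F$ is injective.

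\begin{lem}\label{lem:embedded}
Start from an embedded stage. As $\delta\to0$, the map $\bar F_+$ tends uniformly to $\bar F$, and the new stage is eventually embedded. The first stage is embedded for large $N$.
\end{lem}

\begin{proof}
Let $x$ be at distance $\lambda>0$ from $\Omega'_+$. It lies between the two rays of a new cell, whose polar coordinates we use. Let $P$ be the vertex where the first ray starts, and let $\bd(P),\bt(P)$ be the vectors of the old stage at $P$. The ray is mapped to a straight line, and the aperture of the cell is $o(1)$. So Lemma~\ref{lem:cell}(iii) gives, uniformly in $x$,
\begin{equation}\label{eq:radial}
\partial_rF_+(x)=\bd(P)+o(1),\qquad F_+(x)=f(P)+\lambda\bd(P)+o(1+\lambda).
\end{equation}
In $D^2$, the point $x$ is $o(1)$-close to the point at distance $\lambda$ on the normal of $\partial\Omega$ at $P$. Hence $\bar F_+\to\bar F$ uniformly.

Across the new sector, $\bt$ turns by at most $1/4$. Beyond the sector, $\partial_\vartheta F_+$ is a positive combination of the vectors $\bt$ and $\partial_\vartheta\bd$ of its outer arc. By Lemma~\ref{lem:cell}(iii), these two vectors make an angle at most $\pi/4$. As $\pi/4+1/4<\pi/3$, we find:
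\begin{itemize}
\item[$(*)$] $\partial_\vartheta F_+$ is nonzero, orthogonal to $\partial_rF_+$, and makes an angle less than $\pi/3$ with $\bt(P)$.
\end{itemize}
The same holds for the derivative of $\bar F_+$ along $\partial D^2$.

Suppose that, along a sequence $\delta\to0$, there are points $x\ne y$ with $\bar F_+(x)=\bar F_+(y)$. Since $\bar F$ is injective, we may assume that $x$ and $y$ tend to the same point $z\in D^2$.

If $z$ is interior to $\Omega$, then eventually $F_+=F$ near $z$, which is impossible. If $z\in\partial\Omega$, then $dF_+$ tends to $df_z$ uniformly on the segment $[x,y]$ of $D^2$, because the frame turns at speed at most $2$ along the new radii. So $F_+(x)\neq F_+(y)$.

Finally, let $z$ lie outside $\Omega$, on the normal at $z_0\in\partial\Omega$. The points $x$ and $y$ are both finite or both ideal. Join them by the short arc of a curve equidistant from $\Omega'_+$, or of $\partial D^2$, followed by a radial segment. All the vertices involved tend to $z_0$. By~\eqref{eq:radial} and $(*)$, the difference of the images has the form $LV+L'V'$, where $(L,L')\ne(0,0)$ and
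\[
V'=\bd(z_0)+o(1),\qquad |V|\le1,\qquad \langle V,\bd(z_0)\rangle=o(1),\qquad \langle V,\bt(z_0)\rangle\ge\tfrac12-o(1).
\]
The vectors $V,V'$ are independent, so the images differ. This is a contradiction.

For the first stage, the same estimates give $F(r,\vartheta)=r\,((\cos\vartheta,\sin\vartheta,0)+o(1))$ as $N\to\infty$, up to a rigid motion. Two points with the same image thus have nearly the same angle $\vartheta$, and the last argument applies.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:C11}]
Lemma~\ref{lem:embedded} provides a sequence of embedded stages. The sets $\Omega'_n$ exhaust $\H^2$, and $f_n$ is not modified on $\Omega_n'$ at later stages. So the $f_n$ define a $C^{1,1}$ isometric immersion $f$ of $\H^2$, smooth outside a locally finite union of arcs.

The curve $\bar F_n|_{\partial D^2}$ has a finite length $L_n$. Once stage $n$ is built, choose $\eps_n>0$ with
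\[
3\eps_n\le\min_{|x-y|\ge1/n}|\bar F_n(x)-\bar F_n(y)|,\qquad (L_n+1)\,\eps_n^{1/n}\le1/n .
\]
Choose the later stages so that $|\bar F_j-\bar F_n|\le\eps_n$ for all $j>n$. Then $\bar F_n$ converges uniformly to an injective continuous extension of $\iota\circ f$, which maps $\partial D^2$ into the unit sphere. In particular $f$ is a proper embedding. The limit set is a simple closed curve, covered by $L_n/\eps_n+1$ balls of radius $2\eps_n$. Its Hausdorff dimension is therefore~$1$.
\end{proof}

\section{Proof of Proposition~\ref{prop:obstruction}}

Let $f:\H^2\to\E^3$ be a bounded $C^{1,\alpha}$ isometric immersion, with $\alpha>2/3$. We find a strict local maximum of a height function, by a variant of Omori's maximum principle~\cite{omori}, and then show that there can be none.

\paragraph{A local maximum.}
Let $r$ be the distance to a fixed point. The Hessian of $\log\cosh r$ is at most $h$, and $|f|^2-\log\cosh r$ attains its maximum somewhere. Use normal coordinates $x$ centered there, and put $\bar f=f-f(0)$. For some $\xi\in\R^2$,
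\begin{equation}\label{eq:max}
2\langle f(0),\bar f(x)\rangle\le\langle\xi,x\rangle+\tfrac12|x|^2-|\bar f(x)|^2=\langle\xi,x\rangle-\tfrac12|x|^2+o(|x|^2).
\end{equation}
Let $y(x)=df_0^T\bar f(x)$ be the tangential part of $\bar f$. Since $f$ is isometric and $C^{1,\alpha}$, we have $dy^Tdy=I+O(|x|^{2\alpha})$. So $y$ is $(1+O(t^{2\alpha}))$-bi-Lipschitz on the disk of radius $t$. By polarization,
\[
\langle y(x),y(x')\rangle=\langle x,x'\rangle+O(t^{2+2\alpha})\qquad(|x|,|x'|\le t).
\]
Take $t=|x|$, and let $x'/t$ run over an orthonormal basis. This gives $y(x)-2y(x/2)=O(|x|^{1+2\alpha})$. Summing over dyadic scales, $y(x)=x+O(|x|^{1+2\alpha})=x+o(|x|^2)$. We may thus replace $\langle\xi,x\rangle$ by $\langle df_0(\xi),\bar f(x)\rangle$ in~\eqref{eq:max}. So the height $\langle f,e\rangle$, with $e=2f(0)-df_0(\xi)$, has a strict local maximum at $0$.

\paragraph{The degree of the Gauss map.}
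Orient the surface so that its Gauss map satisfies $\bn(0)=e/|e|$. Let $V$ be a small open square about $0$. We use the change of variables formula of~\cite{CDS}. It states that, for a $C^{1,\alpha}$ isometric immersion of a $C^2$ metric of curvature $\mathcal K$, with $\alpha>2/3$,
\[
\int_{V'}\varphi(\bn)\,\mathcal K\,dA=\int_{S^2}\varphi(z)\deg(\bn,V',z)\,dz
\]
for every relatively compact open set $V'$ in a chart and every continuous $\varphi$ supported outside $\bn(\partial V')$. As $\mathcal K=-1$, the degree is at most $-1$ at every $z\in\bn(V')\setminus\bn(\partial V')$.

Since $\alpha>1/2$, the map $\bn$ sends line segments to null sets. Choose $z$ close to $\bn(0)$ and outside the images of the sides of all dyadic subsquares of $V$. By additivity of the degree, the fiber $\bn^{-1}(z)$ meets at most $|\deg(\bn,V,z)|$ subsquares of each generation. So it is finite in $V$, and each of its points has negative index.

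On the other hand, $\langle f,z\rangle$ attains its maximum over $\overline V$ at an interior point, where $\bn=z$. Near this point the surface is the graph over $z^\perp$ of a $C^1$ function, with an isolated critical point that is a local maximum. In dimension two the gradient has index $+1$ at such a point~\cite{amann}, and so does $\bn$. This contradiction ends the proof.\qed

\end{document}
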